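\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\de}{\partial}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\newcommand{\bg}{\mathrm{bg}}
\newcommand{\dr}{\mathrm{dr}}
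\newcommand{\tr}{\mathrm{tr}}
\newcommand{\step}[2]{\smallskip\underline{Step #1.} \emph{#2}}

\begin{document}

\title[Sharp rate of regularity loss for the 2D Euler equations]{The sharp rate of regularity loss for the 2D Euler equations in the Yudovich class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor in time, how fast a bounded vorticity can lose regularity. If a scalar is transported by a field with exponentially integrable gradient, its regularity deteriorates no faster than the corresponding Fourier weight does under Burgers' equation. We show that solutions of the 2D Euler equations attain this rate at all times. In particular, for each $0<s<1$ there is a bounded vorticity in $H^s$ whose Sobolev exponent is comparable to $1/(1+t)$ for all $t>0$.
\end{abstract}

\maketitle

\section{Introduction and main results}

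This paper concerns the regularity of an ideal planar fluid over long times. On the torus $\T^2=\R^2/2\pi\Z^2$, the vorticity $\omega$ and the velocity $u$ of such a fluid solve the Euler equations
\begin{equation}\label{eq:euler}
\begin{cases}
\de_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,\\
\omega(0,\cdot)=\omega_0,
\end{cases}
\end{equation}
where $\nabla^\perp=(-\de_2,\de_1)$. Yudovich \cite{Y} proved that every bounded mean-free $\omega_0$ generates a unique global solution. The gradient of its velocity may be unbounded, but it is exponentially integrable. It is therefore natural to study \eqref{eq:euler} together with the linear problem
\begin{equation}\label{eq:transport}
\begin{cases}
\de_t\theta+u\cdot\nabla\theta=0,& t>0,\ x\in\T^d,\\
\theta(0,\cdot)=\theta_0,
\end{cases}
\end{equation}
for divergence-free fields whose gradient lies in the Orlicz space $L^{\exp}$.

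Such fields can destroy regularity. Bahouri and Chemin \cite{BC} showed that Sobolev exponents decay at most exponentially in time. Bru\`e and Nguyen \cite{BN} improved this to a decay of order $1/t$ for bounded solutions. They also showed that their estimates are sharp for \eqref{eq:transport}, using velocity fields obtained by the technique of \cite{ACM}, which are not required to solve \eqref{eq:euler}.

De Nitti, Meyer, and Seis \cite{DMS} asked which regularity suffers no loss. They considered the spaces $H^{\exp,a,s}$ with Fourier weight $\exp(s\log^a|\eta|)$. For $a\le1/2$ and $\nabla u\in L^1_t\mathrm{BMO}_x$, they proved that $L^\infty\cap H^{\exp,a,s}$ is preserved, with a norm that grows at most exponentially. For $a>1/2$, and also for $H^s$ with $s<1/2$, they built an Euler solution that leaves the initial space during a short time interval. We refer to \cite{CCS} for logarithmic regularity of Euler solutions, and to \cite{FJ} for sharp linear results with Osgood--Sobolev fields.

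Less is known about the amount of regularity that an Euler solution actually loses. Jeong \cite{J} found bounded vorticities whose gradient loses integrability continuously, again for a short time. The gap loss of C\'ordoba, Mart\'inez-Zoroa, and O\.za\'nski \cite{CMO} takes place outside the Yudovich class. Results on small-scale creation, such as \cite{D,KS,Z} and the recent \cite{AS,CZ}, concern the growth of norms of regular solutions, which keep their Sobolev exponent. To our knowledge, it was not known whether the Sobolev exponent of a Yudovich solution can tend to zero at all, let alone at the rate $1/t$.

We show that it can, as part of a result for general weights. A \emph{profile} is a concave increasing bijection $\Phi:[0,\infty)\to[0,\infty)$ such that
\[
s_\Phi\coloneqq\lim_{\ell\to\infty}\Phi(\ell)/\ell<1 .
\]
We write $\Phi'$ for its right derivative, and $H^\Phi(\T^d)$ for the space of functions with
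\[
\norm{f}_{H^\Phi}^2\coloneqq\sum_{\eta\in\Z^d\setminus\{0\}}e^{2\Phi(\log|\eta|)}|\hat f(\eta)|^2<\infty .
\]
The choices $\Phi(\ell)=s\ell$ and $\Phi(\ell)=s\ell^a$ give $H^s$ and $H^{\exp,a,s}$. For $\tau\ge0$, we define a smaller profile $\Phi_\tau$ by
\begin{equation}\label{eq:burgers}
\Phi_\tau\bigl(\ell+\tau\Phi(\ell)\bigr)=\Phi(\ell).
\end{equation}
This is the solution by characteristics of Burgers' equation $\de_\tau\Phi_\tau+\Phi_\tau\de_\ell\Phi_\tau=0$, and $(\Phi_\tau)_{\tau'}=\Phi_{\tau+\tau'}$. The upper bound on the loss reads as follows.

\begin{theorem}[Propagation of regularity]\label{th:transport}
Let $d\ge2$ and $q\in(2,\infty]$. Let $u\in L^1_{\mathrm{loc}}([0,\infty);W^{1,1}(\T^d))$ be divergence-free, with
\[
V(t)\coloneqq\int_0^t\norm{\nabla u(t',\cdot)}_{L^{\exp}}\dd t'<\infty\qquad\text{for all }t>0 .
\]
For every profile $\Phi$ and every $\theta_0\in H^\Phi\cap L^q$, the renormalized solution of \eqref{eq:transport} satisfies
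\begin{equation}\label{eq:main}
\norm{\theta(t,\cdot)}_{H^{\Phi_\tau}}\le C\bigl(\norm{\theta_0}_{H^\Phi}+\norm{\theta_0}_{L^q}\bigr),\qquad \tau=C_*V(t),
\end{equation}
where $C_*=C_*(d,q)$ and $C=C(d,q,\Phi)$. If $\Phi\Phi'\le M_0$ on $[1,\infty)$, then
\begin{equation}\label{eq:lossless}
\norm{\theta(t,\cdot)}_{H^{\Phi}}\le Ce^{C_*M_0V(t)}\bigl(\norm{\theta_0}_{H^\Phi}+\norm{\theta_0}_{L^q}\bigr).
\end{equation}
\end{theorem}

For $\Phi(\ell)=s\ell^a$ with $a\le1/2$, estimate \eqref{eq:lossless} contains \cite[Theorem 1.1]{DMS}. It requires neither the BMO condition, nor the square function conditions that may replace it there, nor the boundedness of $\theta_0$. For $\Phi(\ell)=s\ell$, we have $\Phi_\tau(\ell)=s\ell/(1+s\tau)$, which is the rate of \cite{BN}. The proof is short, and it rests on the Lusin--Lipschitz estimate for flows from \cite{CDL,BN}.

Our main result is that the Euler equations attain these bounds. We call a function \emph{odd-odd} if it is odd in both $x_1$ and $x_2$, and we set
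\[
\mathcal X_\Phi\coloneqq\{\omega_0\in H^\Phi(\T^2):\ \omega_0\text{ is odd-odd and }\norm{\omega_0}_{L^\infty}\le1\}.
\]
With the distance of $H^\Phi$, this is a complete metric space.

\begin{theorem}[Sharpness for the Euler equations at all times]\label{th:sharp}
Let $\Phi$ be a profile, and set
\[
M\coloneqq\limsup_{\ell\to\infty}\Phi(\ell)\Phi'(\ell),\qquad c_\Phi\coloneqq10^{-4}(1-s_\Phi).
\]
For all $\omega_0$ in a residual subset of $\mathcal X_\Phi$, the solution of \eqref{eq:euler} behaves as follows.
\begin{enumerate}
\item[(i)] If $M=\infty$, then $\omega(t,\cdot)\notin H^{\Phi_\tau}$ with $\tau=c_\Phi|t|$, for every $t\ne0$.
\item[(ii)] If $0<M<\infty$, then $\limsup_{t\to\infty}e^{-c_\Phi Mt}\norm{\omega(t,\cdot)}_{H^\Phi}=\infty$.
\end{enumerate}
\end{theorem}

Thus the Euler equations preserve the space of mean-free functions in $L^\infty\cap H^\Phi$ if and only if $M<\infty$. By (ii), the exponential growth allowed in \cite[Theorem 1.1]{DMS} does occur in the critical space $H^{\exp,1/2,s}$. For $1/2<a<1$, the two theorems show that the exponent $s\ell^a$ is lowered by an amount comparable to $t\ell^{2a-1}$ at large $\ell$. In Sobolev spaces, they give the following statement.

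\begin{corollary}[The rate $1/t$ is optimal]\label{co:sobolev}
There is an absolute constant $C$ with the following property. For each $s\in(0,1)$, there exists $\omega_0\in H^s(\T^2)$ with $\norm{\omega_0}_{L^\infty}\le1$ such that, for all $t\in\R$,
\[
\frac{s}{1+Cs|t|}\le\sup\{\sigma:\ \omega(t,\cdot)\in H^\sigma(\T^2)\}\le\frac{s}{1+10^{-4}(1-s)s|t|}.
\]
\end{corollary}

\begin{remark}[Other exponents and the flow map]
Let $\sigma\in(0,1]$ and $\delta_yf=f(\cdot+y)-f$. A bounded function with $\norm{\delta_yf}_{L^1}\lesssim|y|^\sigma$ lies in $H^{\sigma/3}$. Hence the solution in Corollary \ref{co:sobolev} belongs to no $W^{\sigma,p}$, $p\ge1$, once $t\ge C_s/\sigma$. The same holds for its inverse flow map $Z$. Indeed, suppose that $\int\dist(Z(x+y),Z(x))\dd x\lesssim|y|^\sigma$. Mollifying $\omega_0$ at scale $|y|^{\sigma/2}$ then gives $\norm{\delta_y\omega(t,\cdot)}_{L^1}\lesssim|y|^{s\sigma/2}$. In particular, $Z$ is not of bounded variation at large times.
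\end{remark}

We make no attempt to optimize the constants. The constant $c_\Phi$ degenerates as $s_\Phi\to1$, and we obtain no result for $H^1\cap L^\infty$. For $s>1$, the vorticity is H\"older continuous and $H^s$ is preserved.

The rate $1/t$ requires a set of area $e^{-CA}$, with $A\gg1$ and $C$ independent of $t$, to be stretched by a factor $e^{ctA}$. A single passage near a hyperbolic point cannot do this at large times, because the set has to be folded repeatedly. We obtain the folding by making the strain at the origin oscillate. The oscillation alternately activates two weak layers of vorticity, and these stir the fluid between them.

Several ingredients come from earlier work. The source of the strain is a modification of the Bahouri--Chemin cross \cite{BC}, which is also the basis of the examples in \cite{D,DMS,J}. We compute the strain with a version of the lemma of Kiselev and \v{S}ver\'ak \cite{KS}, as refined by Zlato\v{s} \cite{Z}. Models that keep only the leading term of that lemma appear in \cite{EJ}. Stirring by alternating flows goes back to Aref \cite{A}, and our flow resembles the sine flow of Pierrehumbert \cite{P}. We follow Bourgain and Li \cite{BL} in converting Lagrangian deformation into norm growth by means of an oscillatory perturbation. The use of approximate solutions of very high order to absorb a crude stability bound is in the spirit of Grenier \cite{G}. Baire's theorem was applied to small-scale creation in \cite{AS}.

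\subsection{Outline}
Section \ref{sec:prelim} collects estimates on function spaces, flows, and the Biot--Savart law. Section \ref{sec:prop} contains the proof of Theorem \ref{th:transport}, and Section \ref{sec:ex} that of Theorem \ref{th:sharp}.
\medskip

\emph{Notation.} We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$. The constants $C,c>0$ may differ at each occurrence, and their dependencies are stated where they matter. The disc of radius $r$ about the origin is $D_r$. We put $\Lambda\coloneqq\Phi^{-1}$ and $\Lambda_\tau(m)\coloneqq\Lambda(m)+\tau m$. Then $\Lambda$ is convex and $\Lambda_\tau=\Phi_\tau^{-1}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weighted Sobolev spaces}
We measure the oscillation of $f\in L^2(\T^d)$ at scale $h>0$ by
\[
K(h,f)^2\coloneqq\sum_{\eta\in\Z^d}\min\{1,h|\eta|\}^2|\hat f(\eta)|^2 ,
\]
which is nondecreasing in $h$. Let $P_hf$ be the projection of $f$ onto the wave numbers $|\eta|\le1/h$. Plancherel's theorem and the bound $\fint_{|y|\le h}|e^{i\eta\cdot y}-1|^2\dd y\gtrsim\min\{1,h|\eta|\}^2$ give
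\begin{equation}\label{eq:K}
\norm{f-P_hf}_{L^2}+h\norm{\nabla P_hf}_{L^2}\lesssim K(h,f)\lesssim\sup_{|y|\le h}\norm{\delta_yf}_{L^2},
\end{equation}
with constants that depend only on $d$.

\begin{lemma}[Norm equivalence]\label{lm:norm}
With constants that depend on $\Phi$ but not on $\tau\ge0$, we have
\[
\norm{f}_{H^{\Phi_\tau}}^2\approx K(1,f)^2+\int_0^\infty e^{2m}K\bigl(e^{-\Lambda_\tau(m)},f\bigr)^2\dd m .
\]
In particular, $e^mK(e^{-\Lambda_\tau(m)},f)\lesssim\norm{f}_{H^{\Phi_\tau}}$ for $m\ge1$.
\end{lemma}

\begin{proof}
Fix $\eta\ne0$ and let $m_0=\Phi_\tau(\log|\eta|)$. The coefficient of $|\hat f(\eta)|^2$ on the right-hand side is
\[
1+\int_0^{m_0}e^{2m}\dd m+\int_{m_0}^\infty e^{2m-2(\Lambda_\tau(m)-\Lambda_\tau(m_0))}\dd m .
\]
Since $s_\Phi<1$, there are $c,m_1>0$ such that $\Lambda'\ge1+c$ on $[m_1,\infty)$. Hence $\Lambda_\tau(m)-\Lambda_\tau(m_0)\ge(1+c)(m-m_0-m_1)$ for $m\ge m_0$, and the coefficient is comparable to $e^{2m_0}$. For the last claim, restrict the integral to $[m-1,m]$ and use the monotonicity of $K$.
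\end{proof}

\subsection{Flows of fields with exponentially integrable gradient}
We use the norm
\[
\norm{f}_{L^{\exp}}\coloneqq\inf\Bigl\{\lambda>0:\ \fint_{\T^d}e^{|f|/\lambda}\dd x\le2\Bigr\}.
\]
A field $u$ as in Theorem \ref{th:transport} is log-Lipschitz with a constant that is locally integrable in time \cite[Lemma A.1]{BN}. Its flow $X_t$ consists of measure-preserving homeomorphisms, and the renormalized solution \cite{DL} of \eqref{eq:transport} is $\theta_0\circ X_t^{-1}$.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator. Every continuous $f\in W^{1,1}(\T^d)$ satisfies
\begin{equation}\label{eq:max}
|f(x)-f(x')|\lesssim\dist(x,x')\bigl(\mathcal M|\nabla f|(x)+\mathcal M|\nabla f|(x')\bigr);
\end{equation}
see \cite[Appendix A]{CDL}. The next lemma is the flow estimate of \cite{BN}, adapted to bounds that are only integrable in time.

\begin{lemma}[Lusin--Lipschitz estimate]\label{lm:lusin}
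For all $t,\lambda\ge0$, there is a set $G\subset\T^d$ with $|\T^d\setminus G|\le C_de^{-\lambda}$ on which $X_t^{-1}$ is Lipschitz with constant $e^{C_dV(t)\lambda}$.
\end{lemma}

\begin{proof}
We may assume $V(t)>0$. Let $n(t')=\norm{\nabla u(t',\cdot)}_{L^{\exp}}$. Jensen's inequality and the $L^2$ maximal inequality give
\[
\int e^{\mathcal M|\nabla u|/n}\dd x\le\int\bigl(\mathcal Me^{|\nabla u|/2n}\bigr)^2\dd x\le C_d
\]
whenever $n>0$. Set $g(x)=\int_0^t\mathcal M|\nabla u|(t',X_{t'}(x))\dd t'$. We apply Jensen's inequality with the probability measure $n\dd t'/V(t)$ and use that the flow preserves measure. This yields $\int e^{g/V(t)}\dd x\le C_d$. By \eqref{eq:max} and Gr\"onwall's lemma,
\[
\dist(x,x')\le e^{C(g(x)+g(x'))}\dist(X_t(x),X_t(x')).
\]
The set $G=X_t(\{g\le\lambda V(t)\})$ therefore has the required properties.
\end{proof}

\subsection{The Biot--Savart law}
We write $u[f]=\nabla^\perp\Delta^{-1}f$ for the velocity on $\T^2$. If $f$ is supported in $D_1$, we write $v[f]=\nabla^\perp\frac1{2\pi}\log|\cdot|*f$ for the velocity on $\R^2$. In that case $|\nabla(u[f]-v[f])|\lesssim\norm{f}_{L^\infty}$ on $D_2$, because the two Green functions differ by a smooth function on $D_3$.

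A vector field is \emph{symmetric} if its $j$-th component is odd in $x_j$ and even in the other variable. Odd-odd vorticities generate symmetric fields, and they remain odd-odd under \eqref{eq:euler}. We use the following classical facts; see \cite{Y,MB,MP,BN}.

\begin{enumerate}
\item[(F1)] The fields $u[f]$ and $v[f]$ are log-Lipschitz with constant $C\norm{f}_{L^\infty}$, and $\norm{\nabla u[f]}_{L^{\exp}}\lesssim\norm{f}_{L^\infty}$. If $f$ is odd-odd, it follows that
\[
|u_j[f](x)|+|v_j[f](x)|\lesssim\norm{f}_{L^\infty}|x_j|\log\frac1{|x_j|}\qquad\text{on }D_{1/2}.
\]
\item[(F2)] If $\norm{\omega_0}_{L^\infty}\le1$ and $0\le t\le T$, the Euler flow $X_t$ and its inverse are H\"older continuous. The exponent and the constant depend only on $T$.
\item[(F3)] If $\norm{f}_{L^\infty}\le\lambda$ and $0<\alpha<1$, then $\norm{\nabla u[f]}_{L^\infty}\le C_\alpha\lambda\log(e+\norm{f}_{C^\alpha}/\lambda)$, and likewise for $v[f]$.
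\item[(F4)] On the unit ball of $L^\infty$, the map $\omega_0\mapsto u(t,\cdot)$ is continuous from $L^2$ to $L^2$.
\end{enumerate}
Let $|f_0|\le\lambda$ and $|\nabla f_0|\le\lambda e^L$ with $L\ge1$. For a flow as in (F2), the facts (F2) and (F3) give
\begin{equation}\label{eq:loglip}
\norm{\nabla u[f_0\circ X_t^{-1}]}_{L^\infty}\le C_T\lambda L,\qquad 0\le t\le T,
\end{equation}
and the same bound holds for $v$.

\subsection{Logarithmic coordinates}
Given a large number $A$, we set $p_j(x)\coloneqq A^{-1}\log(1/|x_j|)$ and $\min p\coloneqq\min\{p_1,p_2\}$. The following lemma is a variant of those in \cite{KS,Z}.

\begin{lemma}[Strain of a slowly varying vorticity]\label{lm:strain}
Let $f$ be Lipschitz and compactly supported in $(0,\infty)^2$. Set
\[
\tilde\omega(x)=\sign(x_1x_2)f(p(x)),\qquad\sigma(r)=\frac2\pi\int_0^rf(q,q)\dd q .
\]
For large $A$ and $x\in D_{1/2}$ off the axes,
\[
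\frac{u_1[\tilde\omega](x)}{x_1}=A\sigma(\min p(x))+O(1),\qquad\frac{u_2[\tilde\omega](x)}{x_2}=-A\sigma(\min p(x))+O(1).
\]
The constants depend only on the Lipschitz norm and the support of $f$.
\end{lemma}

\begin{proof}
It suffices to consider $v=v[\tilde\omega]$ and $x_1,x_2>0$. We have
\[
\de_1v_1=-\de_2v_2=\mathrm{p.v.}\,\mathcal K*\tilde\omega,\qquad\mathcal K(z)=\frac{z_1z_2}{\pi|z|^4}.
\]
Let $r=|x|$ and suppose that $x_2\ge x_1$; the other case is symmetric. On the disc $|x'-x|\le r/4$ we have $|\de_2\tilde\omega|\lesssim1/r$. As $\mathcal K$ is odd in $z_2$, this disc contributes $O(1)$ to the convolution. So does the rest of $D_{2r}$. Outside $D_{2r}$, we have $\mathcal K(x-x')=\mathcal K(x')+O(r|x'|^{-3})$. Writing $x'=e^{-Aq}(\cos\phi,\sin\phi)$, we obtain
\[
\de_1v_1(x)=\frac{4A}\pi\int_{-\infty}^{A^{-1}\log(1/r)}\int_0^{\pi/2}f\Bigl(q-\frac{\log\cos\phi}A,\,q-\frac{\log\sin\phi}A\Bigr)\cos\phi\sin\phi\dd\phi\dd q+O(1).
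\]
Only a bounded range of $q$ contributes, so replacing the value of $f$ by $f(q,q)$ costs $O(1)$. Since $\log(1/r)=A\min p+O(1)$, we find $\de_1v_1=A\sigma(\min p)+O(1)$.

We now integrate in $x_1$, starting from the axis, where $v_1=0$. For $0<x_1'<x_1$ we have $A|\min p(x_1',x_2)-\min p(x)|\le\log(x_1/x_1')$, and this has mean one on $(0,x_1)$. The first formula follows, and the second is proved in the same way.
\end{proof}

\section{Propagation of regularity for the transport equation}\label{sec:prop}

The Burgers law \eqref{eq:burgers} comes from matching two quantities. At scale $e^{-\ell}$, the norm of $H^\Phi$ allows an $L^2$ error of size $e^{-\Phi(\ell)}$. Outside a set that produces a smaller error than this, the flow distorts lengths by at most $e^{CV\Phi(\ell)}$.

\begin{proof}[Proof of Theorem \ref{th:transport}]
\step{1}{Estimate at a single scale.}
Fix $t$, $m\ge0$, and $h>0$. We apply Lemma \ref{lm:lusin} with $\lambda=2m/(\frac12-\frac1q)$. It provides a set $G$ on which $Z=X_t^{-1}$ is Lipschitz with constant $e^{\tau m}$, where $\tau=C_*V(t)$ and $C_*=2C_d/(\frac12-\frac1q)$.

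Let $|y|\le he^{-\tau m}$ and $G_y=G\cap(G-y)$. H\"older's inequality gives
\[
\norm{\delta_y\theta(t,\cdot)}_{L^2(\T^d\setminus G_y)}\lesssim e^{-2m}\norm{\theta_0}_{L^q}.
\]
For $x\in G_y$ we have $\dist(Z(x+y),Z(x))\le h$. We split $\theta_0=P_h\theta_0+(\theta_0-P_h\theta_0)$ and apply \eqref{eq:max} to the first part. As $Z$ preserves measure,
\[
\norm{\delta_y\theta(t,\cdot)}_{L^2(G_y)}\lesssim h\norm{\mathcal M|\nabla P_h\theta_0|}_{L^2}+\norm{\theta_0-P_h\theta_0}_{L^2}\lesssim K(h,\theta_0).
\]
By \eqref{eq:K}, we conclude that
\begin{equation}\label{eq:onescale}
K\bigl(he^{-\tau m},\theta(t,\cdot)\bigr)\lesssim K(h,\theta_0)+e^{-2m}\norm{\theta_0}_{L^q}.
\end{equation}

\step{2}{Integration over the scales.}
We take $h=e^{-\Lambda(m)}$ in \eqref{eq:onescale}, multiply by $e^m$, and take the $L^2$ norm in $m$. The mean and the $L^2$ norm of $\theta$ are conserved, so $K(1,\theta(t,\cdot))=K(1,\theta_0)$. Lemma \ref{lm:norm} now gives \eqref{eq:main}.

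\step{3}{The case without loss.}
Suppose that $\Phi\Phi'\le M_0$ on $[1,\infty)$, and write $\ell=\ell'+\tau\Phi(\ell')$. By concavity,
\[
\Phi(\ell)-\Phi_\tau(\ell)=\Phi(\ell'+\tau\Phi(\ell'))-\Phi(\ell')\le M_0\tau\qquad\text{if }\ell'\ge1.
\]
If $\ell'<1$, the difference is at most $\Phi(1+\tau\Phi(1))\le\Phi(1)+M_0\tau$. Hence \eqref{eq:lossless} follows from \eqref{eq:main}.
\end{proof}

\section{Construction of the counterexample}\label{sec:ex}

Theorem \ref{th:sharp} will follow from the next statement by Baire's theorem. We set $c_1\coloneqq(1-s_\Phi)/7000$, so that $c_1>c_\Phi$.

\begin{proposition}[Norm inflation]\label{pr:inflation}
There are absolute constants $c_0,C_0>0$ with the following property. Let $T>0$ and $\nu\in(0,1]$, and let $\omega_0^\bg\in\mathcal X_\Phi$ be smooth and vanish near the origin. For every sufficiently large $m$ with $\Lambda(m)\le m^3$, there is a Lipschitz function $\omega_0\in\mathcal X_\Phi$ such that
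\begin{equation}\label{eq:inflation}
\norm{\omega_0-\omega_0^\bg}_{H^\Phi}\le C_0\nu,\qquad K\bigl(e^{-\Lambda(m)-c_1Tm},\omega(T,\cdot)\bigr)\ge c_0\nu e^{-m}.
\end{equation}
\end{proposition}

The datum has the form
\begin{equation}\label{eq:datum}
\omega_0=\omega_0^\bg+\omega_0^\dr+\omega_0^V+\omega_0^H+\omega_0^\tr ,
\end{equation}
and the last four terms play the following roles.

The \emph{driver} $\omega^\dr$ creates a strain at the origin. This strain has size comparable to $m$ and changes sign periodically. It deforms a much smaller region, the \emph{core}, into a thin horizontal strip, then into a thin vertical strip, and so on.

The core contains two oscillatory \emph{layers} $\omega^V$ and $\omega^H$. The velocity of a layer is negligible at distances much larger than its wavelength. The layer $\omega^V$ comes within about a wavelength of the center of the core only when the strip is horizontal, and it then induces a vertical shear there. Half a period later, $\omega^H$ induces a horizontal shear. In coordinates that move with the strain, both shears are very strong.

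The \emph{tracer} $\omega^\tr$ lies near the center of the core, and these shears carry it to high frequencies.

Until the end of the proof of Proposition \ref{pr:inflation}, constants may depend on $\Phi$, $T$, $\nu$, $\omega_0^\bg$, and the order of any derivatives involved. They never depend on $m$, which is taken as large as needed.

\subsection{Construction of the perturbation}
We fix
\[
N=\lceil T\rceil,\qquad\delta=\frac TN\le1,\qquad B=\frac{10}{1-s_\Phi},
\]
and we let the remaining parameters depend on $m$:
\begin{equation}\label{eq:param}
\begin{gathered}
A=\frac m{B+7},\qquad \ell=\Lambda(m),\qquad k=\exp\Bigl(\frac{\delta A}{4\pi^2}\Bigr),\qquad\eps=k^{-9/10},\qquad\beta=\eps k=k^{1/10},\\
r_1=e^{-(B+5)A},\qquad r_0=e^{-(B+6)A},\qquad b=\nu e^{-A},\qquad\Xi=r_0e^\ell .
\end{gathered}
\end{equation}
Every positive power of $k$ dominates every power of $A$, and $k^{39}\le e^A$. Since $s_\Phi<1$, we have $m\le\ell\lesssim A^3$. In particular, $\Xi\ge e^A$.

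\smallskip
\emph{The driver.} Choose $\varphi\in C_c^\infty((0,1))$ with $0\le\varphi\le1$ and $\int\varphi=1/2$. Choose $g\in C_c^\infty(\R)$ with $|g|\le1$ and $g(t)=\cos(2\pi t/\delta)$ on $[0,T]$. We prescribe the strain, as a function of the logarithmic scale $r$, by
\[
\sigma(t,r)\coloneqq\frac2\pi\int_0^r\Bigl(\varphi(q-B-1)+\tfrac12g(t)\varphi(q-B-2)-\varphi(q-B-3)\Bigr)\dd q .
\]
This function vanishes for $r\le B+1$ and is nonnegative for $r\le B+3$. Moreover,
\begin{equation}\label{eq:sigma}
\sigma(t,r)\ge\frac1{2\pi}\quad\text{for }r\in[B+2,B+3],\qquad\sigma(t,r)=\frac{g(t)}{2\pi}\quad\text{for }r\ge B+4 .
\end{equation}
The first of the three terms creates a steady current. The second is a signal carried across the diagonal by this current. The third cancels the steady strain at smaller scales.

\begin{lemma}[Solution of the limit problem]\label{lm:model}
There is a Lipschitz function $f=f(t,p)$ on $[0,T]\times\R^2$, independent of $m$, such that
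\[
\de_tf+\sigma(t,\min p)(\de_{p_2}-\de_{p_1})f=0\quad\text{a.e.},\qquad\frac2\pi\int_0^rf(t,q,q)\dd q=\sigma(t,r).
\]
It satisfies $|f|\le1$, and it is supported in $\{\min p\ge B,\ p_1+p_2\le2B+8\}$.
\end{lemma}

\begin{proof}
In the variables $q=(p_1+p_2)/2$ and $w=(p_2-p_1)/2$, the characteristics are
\[
\dot q=0,\qquad\dot w=\sigma(t,q-|w|).
\]
Let $\zeta:\R\to[0,1]$ be Lipschitz, with $\zeta=0$ on $(-\infty,B]$ and $\zeta=1$ on $[B+1,\infty)$. Since $\sigma\zeta'=0$, the function
\[
f_1=\bigl(\varphi(q-B-1)-\varphi(q-B-3)\bigr)\zeta(\min p)
\]
is a steady solution.

For $q\in(B+2,B+3)$ and $t_0\in\R$, let $w(t;t_0,q)$ be the characteristic with $w=0$ at time $t_0$. It stays in $\{\min p\ge B+1\}$, because all other points are at rest. It is nondecreasing in $t$, and by \eqref{eq:sigma} it crosses $w=0$ with speed at least $1/2\pi$. The flow of a Lipschitz field is bi-Lipschitz. Therefore the map $(t,t_0,q)\mapsto(t,w(t;t_0,q),q)$ is injective and locally bi-Lipschitz, with open image.

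We let $f_2$ equal $\frac12g(t_0)\varphi(q-B-2)$ along this characteristic, and zero outside the image. As $g$ and $\varphi$ have compact support, $f_2$ is a Lipschitz solution on $[0,T]\times\R^2$. On the diagonal it equals $\frac12g(t)\varphi(q-B-2)$. The functions $f_1$ and $f_2$ have disjoint supports, and $f=f_1+f_2$ has all the stated properties.
\end{proof}

We set $\tilde\omega(t,x)\coloneqq\sign(x_1x_2)f(t,p(x))$ and $\omega_0^\dr\coloneqq\tilde\omega(0,\cdot)$.

\smallskip
\emph{The core.} We fix three functions $\chi_1,\chi_2,\chi_3\in C_c^\infty(\R)$, bounded by one in modulus, as follows.
\begin{itemize}
\item $\chi_1$ is even, supported in $[-5,5]$, and equal to one on $[-4,4]$.
\item $\chi_2\not\equiv0$ is odd, supported in $\{1\le|z|\le2\}$, and nonnegative on $(0,\infty)$.
\item $\chi_3$ is supported in $[\frac12,3]$ and equal to one on $[\frac34,\frac94]$.
\end{itemize}
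With $y=x/r_0$, we define
\[
\omega_0^V\coloneqq\eps\chi_1(y_1)\sin(ky_1)\chi_2(y_2/k),\qquad\omega_0^H(x_1,x_2)\coloneqq-\omega_0^V(x_2,x_1).
\]
We let $\omega_0^\tr$ be the odd-odd function that equals $b\chi_3(y_1)\chi_3(y_2)\sin(\Xi y_2)$ in the first quadrant.

\begin{lemma}[Size of the perturbation]\label{lm:size}
The function \eqref{eq:datum} belongs to $\mathcal X_\Phi$ and satisfies the first inequality in \eqref{eq:inflation}.
\end{lemma}

\begin{proof}
The five terms are odd-odd, Lipschitz, and bounded by one, and their supports are disjoint.

On the support of $\omega_0^\dr$ we have $e^{-(B+8)A}\le|x_j|\le e^{-BA}$ and $|\de_j\omega_0^\dr|\lesssim1/|x_j|$. Hence $\norm{\omega_0^\dr}_{L^2}\lesssim e^{-BA}$ and $\norm{\nabla\omega_0^\dr}_{L^2}\lesssim e^{4A}$. The layers obey the same bounds, since their two norms are $O(r_0k^{1/2})$ and $O(k^{3/2})$. Let $s_*=(1+s_\Phi)/2$, so that $H^{s_*}\subset H^\Phi$ and $(1-s_*)B=5$. By interpolation, these three terms have norm $O(e^{-5A+4A})=o(1)$ in $H^\Phi$.

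For large $m$, we have $\Phi'\le1$ on $[\ell,\infty)$, and thus $e^{\Phi(\log|\eta|)}\le e^m\max\{1,e^{-\ell}|\eta|\}$. Up to absolute constants, it follows that
\[
\norm{\omega_0^\tr}_{H^\Phi}\lesssim e^m\bigl(\norm{\omega_0^\tr}_{L^2}+e^{-\ell}\norm{\nabla\omega_0^\tr}_{L^2}\bigr)\lesssim e^mbr_0=\nu.\qedhere
\]
\end{proof}

\subsection{A priori estimates}
Let $(\omega,u)$ be the solution with datum \eqref{eq:datum}, and let $X_t$ be its flow. We write $\omega^\bullet(t,\cdot)=\omega_0^\bullet\circ X_t^{-1}$ for each of the five parts, and $\omega^c\coloneqq\omega^V+\omega^H+\omega^\tr$. All parts are odd-odd and Lipschitz, and $u$ is $C^1$ in space. From now on, $t\in[0,T]$.

The first estimate shows that the driver produces the prescribed strain during the whole time interval. A stability argument in $L^\infty$ suffices, because the logarithm in (F1) is compensated by the slow variation of $\tilde\omega$.

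\begin{lemma}[The strain at the origin]\label{lm:driver}
On $D_{r_1}$, we have
\[
u=S(t)(x_1,-x_2)+W+v[\omega^c],\qquad S(t)=\frac A{2\pi}g(t)+O(1).
\]
The field $W$ is symmetric and divergence-free, and
\begin{equation}\label{eq:W}
\varrho^n|\nabla^nW(t,x)|\lesssim A\varrho^2/r_1\qquad\text{for }|x|\le\varrho\le r_1/2\text{ and }n\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
\step{1}{Location of the supports.}
By (F1), $\log\log(1/|x_j|)$ has a bounded time derivative along trajectories in $D_{1/2}$. Hence there is a constant $L$ such that the region
\[
\mathcal R=\{e^{-LA}\le|x_j|\le e^{-A/L},\ j=1,2\}
\]
contains the supports of $\omega^\dr$ and $\tilde\omega$, as well as the point $x^*=(r_1/A,r_1/A)$. For the same reason, $\omega^c$ is supported in $D_{1/2}$. By (F2), $\omega^\bg$ vanishes on a disc that does not depend on $m$. The field $u[\omega^\bg]$ is bounded, harmonic, and symmetric there, so $|u_j[\omega^\bg]|\lesssim|x_j|$ on $\mathcal R$.

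\step{2}{Stability of the driver.}
Let $\tilde u=A\sigma(t,\min p(x))(x_1,-x_2)$ and $\rho=\omega^\dr-\tilde\omega$. We write
\[
u-\tilde u=(u[\tilde\omega]-\tilde u)+u[\rho]+u[\omega^\bg]+u[\omega^c].
\]
We apply Lemma \ref{lm:strain} to the first term, and (F1) to the second and fourth. Since $|\omega^c|\le\eps\le1/A$, we obtain
\begin{equation}\label{eq:uu}
|u_j-\tilde u_j|\lesssim\bigl(1+A\norm{\rho}_{L^\infty}\bigr)|x_j|\qquad\text{on }\mathcal R .
\end{equation}
Lemma \ref{lm:model} gives $\de_t\tilde\omega+\tilde u\cdot\nabla\tilde\omega=0$ and $|x_j\de_j\tilde\omega|\lesssim1/A$. Therefore, almost everywhere,
\[
|\de_t\rho+u\cdot\nabla\rho|=|(u-\tilde u)\cdot\nabla\tilde\omega|\lesssim A^{-1}+\norm{\rho}_{L^\infty}.
\]
As $\rho(0,\cdot)=0$, Gr\"onwall's lemma yields $\norm{\rho}_{L^\infty}\lesssim1/A$. Thus \eqref{eq:uu} improves to $|u_j-\tilde u_j|\lesssim|x_j|$ on $\mathcal R$.

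\step{3}{Expansion near the origin.}
The flow of $\tilde u$ preserves $x_1x_2$. By Step 2, $|\frac{\mathrm d}{\mathrm dt}\log|x_1x_2||\lesssim1$ along the trajectories that carry $\omega^\dr$. Hence $|x|^2\ge|x_1x_2|\gtrsim e^{-(2B+8)A}$ on the support of $\omega^\dr$, and $\omega=\omega^c$ on $D_{r_1}$.

The field $U=u-v[\omega^c]$ is therefore divergence-free and curl-free on $D_{r_1}$, and $|U|\lesssim Ar_1$ there by (F1). Interior estimates for harmonic functions give $|\nabla^nU|\lesssim Ar_1^{1-n}$ on $D_{r_1/2}$. By symmetry, the Taylor polynomial of degree one of $U$ has the form $S(t)(x_1,-x_2)$. The remainder $W$ then satisfies \eqref{eq:W}.

At $x^*$, estimate \eqref{eq:W} gives $U_1/x_1=S+O(1)$. On the other hand, Step 2, (F1), and \eqref{eq:sigma} give $U_1/x_1=Ag/2\pi+O(1)$ at the same point.
\end{proof}

We remove the linear strain by the change of variables
\begin{equation}\label{eq:y}
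x=r_0\bigl(\mu(t)y_1,\ \mu(t)^{-1}y_2\bigr),\qquad\mu(t)\coloneqq\exp\int_0^tS(t')\dd t'.
\end{equation}
The flow preserves area in the variable $y$ as well. By Lemma \ref{lm:driver} and the choice of $k$,
\begin{equation}\label{eq:mu}
\log\mu(t)=\sin(2\pi t/\delta)\log k+O(1).
\end{equation}
In particular, $k^{-1}\lesssim\mu\lesssim k$.

\begin{lemma}[Confinement of the core]\label{lm:conf}
We have
\begin{equation}\label{eq:lip}
\norm{\nabla u}_{L^\infty}\lesssim A,\qquad\norm{\nabla v[\omega^\tr]}_{L^\infty}\le k^{-36},\qquad|\nabla W|\le k^{-36}\quad\text{for }|y|\le10k .
\end{equation}
Every trajectory that meets $\{|y|\le5k\}$ satisfies $y_j(t)=(1+O(\eps A))y_j(t')$ for all $t,t'\in[0,T]$.
\end{lemma}

\begin{proof}
By \eqref{eq:loglip}, the gradients of $u[\omega^\tr]$ and $v[\omega^\tr]$ are $O(b(\ell+A))=O(e^{-A}A^3)$. The other four parts have initial Lipschitz norm at most $e^{CA}$. Hence $\norm{\nabla u}_{L^\infty}\lesssim A$ and $\norm{\nabla v[\omega^c]}_{L^\infty}\lesssim\eps A$. If $|y|\le10k$, then $|x|\lesssim r_0k^2$, and \eqref{eq:W} gives $|\nabla W|\lesssim Ak^2e^{-A}$. This proves \eqref{eq:lip}.

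The field $W+v[\omega^c]$ is symmetric, so $|\dot y_j|\lesssim\eps A|y_j|$ as long as $|y|\le10k$. A continuity argument gives the last claim.
\end{proof}

It follows that $\omega^V$ is supported in $\{|y_1|\le6,\ k/2\le|y_2|\le3k\}$, and that $\omega^H+\omega^\tr$ is supported in $\{|y_1|\le3k,\ |y_2|\le6\}$. Both statements remain true if we exchange $V$ with $H$ and $y_1$ with $y_2$.

\subsection{The velocity induced by the layers}
We now compute the motion in the square $Q\coloneqq[\frac12,3]^2$ of the $y$-plane. The activity of a layer is described by the function
\[
F(\kappa)\coloneqq\kappa\int_0^\infty e^{-\kappa z}\chi_2(z)\dd z,\qquad\kappa>0.
\]
It is positive and continuous, and $F(\kappa)+\kappa|F'(\kappa)|\lesssim e^{-\kappa/2}$.

\begin{lemma}[Alternating shear flow]\label{lm:shear}
For $y\in Q$, the trajectories of $u$ satisfy
\begin{equation}\label{eq:shear}
\dot y=-\eps\begin{pmatrix}F(k^2\mu^2)\,y_1\cos(ky_2)\\ F(k^2\mu^{-2})\,y_2\cos(ky_1)\end{pmatrix}+\mathcal E(t,y),\qquad k|\mathcal E|+|\nabla_y\mathcal E|\le k^{-1/4}.
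\end{equation}
\end{lemma}

\begin{proof}
Passing from $x$ to $y$ multiplies the gradient of a velocity field by at most $Ck^2$. By \eqref{eq:lip} and symmetry, $W$ and $v[\omega^\tr]$ can therefore be included in $\mathcal E$. We will show that $v[\omega^V]$ produces the second component of the main term in \eqref{eq:shear}, up to an admissible error. The argument for $\omega^H$ is the same after exchanging the two coordinates and replacing $\mu$ by $1/\mu$.

\step{1}{The equation in the frame of the layer.}
Let $z=(ky_1,y_2/k)$. Then $x=(l_1z_1,l_2z_2)$ with $l_1=r_0\mu/k$ and $l_2=r_0k/\mu$. We set
\[
\kappa\coloneqq l_2/l_1=k^2\mu^{-2},\qquad\text{so that}\qquad1\lesssim\kappa\lesssim k^4 .
\]
A velocity $(w_1,w_2)$ is represented in this frame by $(w_1/l_1,w_2/l_2)$. The planar Biot--Savart law becomes
\[
v^\kappa[f]=\nabla^\perp G_\kappa*f,\qquad G_\kappa(z)=\frac1{4\pi}\log(z_1^2+\kappa^2z_2^2),
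\]
where $G_\kappa$ is a fundamental solution of $\kappa\de_1^2+\kappa^{-1}\de_2^2$. As a function of $z$, the layer $\omega^V$ solves
\[
\de_t\Omega+\div\bigl((v^\kappa[\Omega]+w)\Omega\bigr)=0,\qquad\Omega(0,z)=\Omega_0(z)\coloneqq\eps\chi_1(z_1/k)\sin(z_1)\chi_2(z_2).
\]
Here $w$ represents $W+v[\omega^H+\omega^\tr]$. We regard it as a given symmetric, divergence-free field. The function $\Omega_0$ is supported in $\mathcal S=\{|z_1|\le5k,\ 1\le|z_2|\le2\}$, and we claim that
\begin{equation}\label{eq:w}
\norm{w(t,\cdot)}_{C^n(\mathcal S)}\lesssim\eps\qquad\text{for every }n .
\end{equation}

To estimate the part that comes from $W$, we use $r_0k^{-2}\lesssim l_j\lesssim r_0k^2$ and \eqref{eq:W} with $\varrho=Cr_0k^2$. This part is $O(Ak^6r_0/r_1)=O(k^{-30})$ in $C^n(\mathcal S)$.

For the other part, note that every derivative of $G_\kappa$ of positive order is bounded on $\{|z_2|\ge1/2\}$. The bounds are uniform because $\kappa\gtrsim1$. The function $\omega^H+\omega^\tr$ is bounded by $\eps$ and supported in $\{|z_1'|\le3k^2,\ |z_2'|\le6/k\}$, which has area $72k$. It is also odd in $z_2'$. We may thus subtract from the kernel its value at $z_2'=0$, and this gains a factor $C/k$. The claim \eqref{eq:w} follows.

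\step{2}{An anisotropic norm.}
Let $R_\kappa f=\de_1\de_2G_\kappa*f$. If $f$ is supported in $\{|z_1|\le5k,\ |z_2|\le2\}$, then
\begin{equation}\label{eq:R}
\norm{R_\kappa f}_{C^n}\lesssim A\norm{f}_{C^{n+1}}.
\end{equation}
Indeed, in the variables $(z_1,\kappa z_2)$, the operator $R_\kappa$ is convolution with $-\mathrm{p.v.}\,\mathcal K$. In these variables the support of $f$ has diameter $O(k^4)$, and its gradient is $O(\norm f_{C^1})$. Distances below one then contribute $O(\norm f_{C^1})$, and larger distances contribute $O(\norm f_{L^\infty}\log k)$. This proves \eqref{eq:R} for $n=0$, and $R_\kappa$ commutes with derivatives.

Now let $f$ be smooth, odd-odd, and supported in $\mathcal S$. Its primitives $\de_j^{-1}f=\int_{-\infty}^{z_j}f$ are supported in $\{|z_1|\le5k,\ |z_2|\le2\}$, and
\[
\norm{\de_1^{-1}f}_{C^n}\lesssim k\norm f_{C^n},\qquad\norm{\de_2^{-1}f}_{C^n}\lesssim\norm f_{C^n},\qquad v^\kappa[f]=\bigl(-R_\kappa\de_1^{-1}f,\ R_\kappa\de_2^{-1}f\bigr).
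\]
For such functions we use the norms
\[
\tn f_n\coloneqq\norm f_{C^n}+k^{-1/2}\norm{\de_1^{-1}f}_{C^n}.
\]
An integration by parts shows that $\tn{\Omega_0}_n\lesssim\eps$. By \eqref{eq:R},
\begin{equation}\label{eq:vk}
\norm{v_1^\kappa[f]}_{C^n}+k^{1/2}\norm{v_2^\kappa[f]}_{C^n}\lesssim Ak^{1/2}\tn f_{n+1}.
\end{equation}
If $\mathsf v$ is a symmetric field, then $\de_1^{-1}\div(\mathsf vf)=\mathsf v_1f+\de_1^{-1}\de_2(\mathsf v_2f)$, and hence
\begin{equation}\label{eq:div}
\tn{\div(\mathsf vf)}_n\lesssim\bigl(\norm{\mathsf v_1}_{C^{n+1}(\mathcal S)}+k^{1/2}\norm{\mathsf v_2}_{C^{n+1}(\mathcal S)}\bigr)\norm f_{C^{n+1}}.
\end{equation}
Set
\[
\mathcal N(f)\coloneqq\div\bigl((v^\kappa[f]+w)f\bigr),\qquad\vartheta\coloneqq Ak^{1/2}\eps=Ak^{-2/5}.
\]
Combining \eqref{eq:w}, \eqref{eq:vk}, and \eqref{eq:div}, we find that
\begin{equation}\label{eq:contr}
\tn{\mathcal N(f)-\mathcal N(f')}_n\lesssim\vartheta\,\tn{f-f'}_{n+2}\qquad\text{whenever }\tn f_{n+2}+\tn{f'}_{n+2}\lesssim\eps .
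\end{equation}

\step{3}{Approximate solutions.}
Estimate \eqref{eq:contr} loses derivatives, so we iterate only finitely many times. Starting from $\Omega_0$, we define
\[
\Omega_{j+1}(t)=\Omega_0-\int_0^t\mathcal N(\Omega_j)\dd t'.
\]
Each $\Omega_j$ is smooth in $z$, odd-odd, and supported in $\mathcal S$. By \eqref{eq:contr}, $\mathcal N(0)=0$, and induction on $j$, we have $\tn{\Omega_{j+1}-\Omega_j}_n\le C_{j,n}\eps\vartheta^{j+1}$ for all $n$. Thus, for each fixed $J\ge1$,
\begin{equation}\label{eq:approx}
\tn{\Omega_J-\Omega_0}_n\le C_{J,n}\eps\vartheta,\qquad|E|\le C_J\vartheta^J,
\end{equation}
where $E\coloneqq\de_t\Omega_J+\mathcal N(\Omega_J)=\mathcal N(\Omega_J)-\mathcal N(\Omega_{J-1})$.

\step{4}{Comparison with the true layer.}
We view $\Omega_J$, $E$, and $\rho\coloneqq\omega^V-\Omega_J$ as compactly supported functions of $x\in\R^2$, and we extend $u$ periodically. Then
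\[
\de_t\rho+u\cdot\nabla\rho+v[\rho]\cdot\nabla\Omega_J=-E,\qquad\rho(0,\cdot)=0 .
\]
Both $\rho$ and $E$ have zero mean and are supported in $D_1$. We test the equation with $\phi=\frac1{2\pi}\log|\cdot|*\rho$. The third term drops out because $v[\rho]=\nabla^\perp\phi$. Integration by parts and Poincar\'e's inequality give
\[
\frac12\frac{\mathrm d}{\mathrm dt}\norm{\nabla\phi}_{L^2}^2=\int\nabla u:\nabla\phi\otimes\nabla\phi\dd x+\int\phi E\dd x\lesssim A\norm{\nabla\phi}_{L^2}^2+\norm E_{L^\infty}\norm{\nabla\phi}_{L^2},
\]
where we used \eqref{eq:lip}. Hence $\norm{v[\rho]}_{L^2(\R^2)}\le C_Je^{CA}\vartheta^J$, with $C$ independent of $J$.

In the variable $x$, the square $Q$ lies at distance at least $cr_0$ from the support of $\rho$, and $v[\rho]$ is harmonic outside this support. The $C^1(Q)$ norm of $v[\rho]$, written in the variable $y$, is therefore at most $C_Je^{C'A}\vartheta^J$, with $C'$ independent of $J$. Since $\vartheta\le e^{-cA}$, we can fix $J$, independently of $m$, so that this is $O(k^{-2})$. Thus $v[\rho]$ can be included in $\mathcal E$.

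\step{5}{The leading term.}
Write $\Omega_0=\Theta(z_1)\chi_2(z_2)$, and let $\Psi=G_\kappa*\Omega_0$. Taking the Fourier transform in $z_1$, we have
\[
\de_2\hat\Psi(\xi,z_2)=\frac\kappa2\,\hat\Theta(\xi)\int\sign(z_2-z')e^{-\kappa|\xi||z_2-z'|}\chi_2(z')\dd z'.
\]
As $\chi_2$ is odd, the function $R_\kappa\Omega_0(\cdot,0)=\de_1\de_2\Psi(\cdot,0)$ is obtained by applying the multiplier $\mathsf m(\xi)=-i\sign(\xi)F(\kappa|\xi|)$ to $\Theta$. The bounds on $F$ give $|\mathsf m(\xi)-\mathsf m(\pm1)|\lesssim|\xi\mp1|$ for all $\xi$, uniformly in $\kappa$. Since $\hat\Theta$ is a linear combination of the functions $\eps k\hat\chi_1(k(\xi\mp1))$, we obtain
\[
R_\kappa\Omega_0(z_1,0)=-\eps F(\kappa)\chi_1(z_1/k)\cos z_1+O(\eps/k)\qquad\text{in }C^1(\R).
\]
By \eqref{eq:R} and \eqref{eq:approx}, $\norm{R_\kappa\Omega_0}_{C^2}\lesssim A\eps$ and $\norm{R_\kappa(\Omega_J-\Omega_0)}_{C^1}\lesssim A\eps\vartheta$. Hence the function $P\coloneqq R_\kappa\Omega_J+\eps F(\kappa)\cos z_1$ satisfies
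\[
|P|+|\de_1P|\lesssim A\eps\vartheta\qquad\text{for }|z_1|\le4k,\ |z_2|\le3/k .
\]

In the variable $y$, the velocity generated by $\Omega_J$ is $\mathcal V=(k^{-1}v_1^\kappa[\Omega_J],\,kv_2^\kappa[\Omega_J])$. By \eqref{eq:vk}, $k|\mathcal V_1|+|\nabla_y\mathcal V_1|\lesssim\vartheta$. The component $v_2^\kappa[\Omega_J]$ vanishes at $z_2=0$, and its $z_2$-derivative is $R_\kappa\Omega_J$. On $Q$, we thus have
\[
\mathcal V_2=-\eps F(\kappa)\,y_2\cos(ky_1)+\int_0^{y_2}P(ky_1,y'/k)\dd y'.
\]
The integral contributes $O(kA\eps\vartheta)=O(A^2k^{-3/10})$ to $k|\mathcal E|+|\nabla_y\mathcal E|$. All errors are therefore $o(k^{-1/4})$, and \eqref{eq:shear} follows.
\end{proof}

\subsection{Proof of the norm inflation}

\begin{proof}[Proof of Proposition \ref{pr:inflation}]
By Lemma \ref{lm:size}, only the second inequality in \eqref{eq:inflation} remains to be proved. We cut $[0,T]$ at the times $t_i=i\delta/2$, $0\le i\le2N$.

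\step{1}{Stretching during half a period.}
Let $i$ be odd. By \eqref{eq:mu}, we have $\mu\gtrsim1$ on $[t_{i-1},t_i]$, so $F(k^2\mu^2)\lesssim e^{-ck^2}$ there. Within distance $1/A$ of the midpoint of this interval, $k^2\mu^{-2}$ stays in a fixed compact subset of $(0,\infty)$. Hence
\[
A^{-1}\lesssim I_i\coloneqq\int_{t_{i-1}}^{t_i}F(k^2\mu^{-2})\dd t\lesssim1 .
\]
We set $\gamma_i(y)\coloneqq I_i\,y_2\sin(ky_1)$.

Consider a trajectory $y(t)$ that stays in $Q$. By \eqref{eq:shear}, both $ky_1$ and $y_2$ vary by $O(k^{-1/4})$ on $[t_{i-1},t_i]$. Let $\xi(t)$ be a tangent vector transported along this trajectory, and let $\tilde\xi=(\xi_1,\xi_2/\beta)$. We differentiate \eqref{eq:shear} in $y$ and use that $k^{-1/4}\beta\le\beta^{-1}$. This gives
\[
\frac{\mathrm d\tilde\xi}{\mathrm dt}=\left[\begin{pmatrix}0&0\\F(k^2\mu^{-2})\,y_2(t_i)\sin(ky_1(t_i))&0\end{pmatrix}+O(\beta^{-1})\right]\tilde\xi .
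\]
We integrate backward in time. If $|\xi_2(t_i)|\le|\xi_1(t_i)|$, we obtain
\begin{equation}\label{eq:cone}
\xi_2(t_{i-1})=\bigl(-\beta\gamma_i(y(t_i))+O(1)\bigr)\xi_1(t_i),\qquad|\xi_1(t_{i-1})|\lesssim|\xi_1(t_i)| .
\end{equation}
For even $i$, we define $I_i$ with $F(k^2\mu^2)$ and set $\gamma_i(y)\coloneqq I_i\,y_1\sin(ky_2)$. Then \eqref{eq:cone} and its hypothesis hold with the two components exchanged.

\step{2}{Good trajectories.}
We call a trajectory \emph{good} if $y(0)\in[1,2]^2$ and $|\sin(ky_j(t_i))|\ge1/A$ for all $i$ and $j$. By Lemma \ref{lm:conf}, all trajectories that start in $[1,2]^2$ stay within distance $o(1)$ of that square. The set $\{y\in Q:|\sin(ky_j)|<1/A\}$ has area $O(1/A)$, and the flow preserves area. Hence the good trajectories fill an area of at least $1/2$ in the $y$-plane.

Fix a good trajectory $y^*$, and let $\gamma_i^*=\gamma_i(y^*(t_i))$. Then $|\gamma_i^*|\gtrsim A^{-2}$, so that
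\[
\beta|\gamma_i^*|\ge\beta^{3/4},\qquad\Gamma\coloneqq\prod_{i=1}^{2N}\beta|\gamma_i^*|\ge\beta^{3N/2}.
\]

\step{3}{Oscillation on a short segment.}
Consider the vertical segment
\[
\mathcal I=\{y^*(T)+(0,s):\ |s|\le\pi/(\Xi\Gamma)\}.
\]
Let $y(t;s)$ be the backward trajectories that start on $\mathcal I$ at time $T$. By Lemma \ref{lm:conf}, they stay in $[\frac34,\frac94]^2$. Let $\xi=\de_sy$, and call $\xi_2$ the \emph{main component} at time $t_i$ if $i$ is even, and $\xi_1$ if $i$ is odd. We claim that, uniformly in $s$ and $y^*$, the main component at time $t_i$ equals
\[
(1+o(1))\prod_{j>i}(-\beta\gamma_j^*)
\]
and dominates the other component in modulus.

This is true for $i=2N$, where $\xi=(0,1)$. Suppose that it holds for some $i\ge1$. Then $|\xi(t_i)|\lesssim\Gamma$, so the curve $y(t_i;\cdot)$ has length $O(1/\Xi)=O(e^{-A})$. On this curve, $\gamma_i=\gamma_i^*+O(ke^{-A})$. The factor in \eqref{eq:cone} is thus $-\beta\gamma_i^*(1+O(\beta^{-3/4}))$, and the claim follows for $i-1$. The number of steps is $2N$, which does not depend on $m$.

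For $i=0$, the claim gives $\Xi y_2(0;s)=\Xi y_2^*(0)\pm\Xi\Gamma s+o(1)$. On $[\frac34,\frac94]^2$ we have $\omega_0=b\sin(\Xi y_2)$. Up to an error $o(b)$, the vorticity on $\mathcal I$ is therefore one full period of a sine wave of amplitude $b$. Consequently,
\begin{equation}\label{eq:osc}
\inf_{\lambda\in\R}\fint_{\mathcal I}|\omega(T,\cdot)-\lambda|^2\ge\frac{b^2}4 .
\end{equation}

\step{4}{Lower bound at the final scale.}
We return to the variable $x$. By \eqref{eq:mu}, $\mu(T)\approx1$. The length of $\mathcal I$ is thus at most
\[
\frac{Cr_0}{\Xi\Gamma}\le e^{-\ell}\beta^{-N}=\exp\Bigl(-\ell-\frac{Tm}{40\pi^2(B+7)}\Bigr)\le h\coloneqq e^{-\Lambda(m)-c_1Tm}.
\]
Here we used $B+7\le17/(1-s_\Phi)$ and $680\pi^2<7000$. Let $\omega_h=P_h\omega(T,\cdot)$. By \eqref{eq:osc} and Poincar\'e's inequality on $\mathcal I$,
\[
\frac{b^2}4|\mathcal I|\le2\int_{\mathcal I}\Bigl(|\omega(T,\cdot)-\omega_h|^2+h^2|\de_2\omega_h|^2\Bigr)\dd x_2 .
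\]
The midpoints of these segments form a compact set $\mathcal G$ of area at least $r_0^2/2$. On each vertical line, Vitali's covering lemma provides disjoint segments whose total length is at least one fifth of the measure of the slice of $\mathcal G$. We sum over these segments, integrate in $x_1$, and use \eqref{eq:K}. This gives
\[
b^2r_0^2\le CK(h,\omega(T,\cdot))^2
\]
with an absolute constant $C$. Since $br_0=\nu e^{-m}$, the proof is complete.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
\step{1}{Topological preliminaries.}
Smooth functions that vanish near the origin are dense in $\mathcal X_\Phi$. To see this, we mollify with a nonnegative radial kernel and then cut off radially near the origin. The second operation converges in $H^1$, because an odd-odd function vanishes at the origin. By (F4), each Fourier coefficient of $\omega(T,\cdot)$ depends continuously on $\omega_0\in\mathcal X_\Phi$. Hence $\omega_0\mapsto\norm{\omega(T,\cdot)}_{H^{\Phi_\tau}}$ is lower semicontinuous.

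\step{2}{Choice of the scale.}
Let $T>0$, $0\le\tau<c_1T$, and $0<j<(c_1T-\tau)M$. By the definition of $M$, there is a sequence $m\to\infty$ along which $\Lambda'(m+j)/m\to1/M$, where $1/\infty=0$. For large $m$ in this sequence, convexity gives $\Lambda(m)\le m\Lambda'(m+j)\le m^3$ and
\[
\Lambda_\tau(m+j)\le\Lambda(m)+j\Lambda'(m+j)+\tau(m+j)\le\Lambda(m)+c_1Tm .
\]
We apply Proposition \ref{pr:inflation}, Lemma \ref{lm:norm}, and Step 1. They show that every ball of radius $2C_0\nu$ in $\mathcal X_\Phi$ contains a datum with
\begin{equation}\label{eq:big}
\norm{\omega(T,\cdot)}_{H^{\Phi_\tau}}\ge ce^{m+j}K\bigl(e^{-\Lambda(m)-c_1Tm},\omega(T,\cdot)\bigr)\ge cc_0\nu e^j .
\end{equation}
The constant $c$ depends only on $\Phi$. We fix $c_2\in(c_\Phi,c_1)$ for the rest of the proof.

\step{3}{Proof of} (i).
If $M=\infty$, then $j$ is arbitrary in \eqref{eq:big}. The closed sets
\[
\{\omega_0\in\mathcal X_\Phi:\ \norm{\omega(T,\cdot)}_{H^{\Phi_{c_2T}}}\le n\},\qquad T\in\mathbb Q\cap(0,\infty),\ n\in\mathbb N,
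\]
therefore have empty interior. Let $\omega_0$ lie outside their union, and suppose that $\omega(t,\cdot)\in H^{\Phi_{c_\Phi t}}$ for some $t>0$. By (F1) and Theorem \ref{th:transport}, applied from time $t$, we have $\omega(T,\cdot)\in H^{\Phi_{\tau}}$ with $\tau=c_\Phi t+C(T-t)$ for all $T>t$. For rational $T$ close to $t$, we have $\tau\le c_2T$, which is a contradiction.

The function $-\omega(-t,\cdot)$ is the solution with datum $-\omega_0$. Intersecting our residual set with its negative thus gives the statement for all $t\ne0$.

\step{4}{Proof of} (ii).
We take $\tau=0$ and $j=c_2MT$ in \eqref{eq:big}, with $T$ large. This shows that the closed sets
\[
\{\omega_0\in\mathcal X_\Phi:\ \norm{\omega(T,\cdot)}_{H^\Phi}\le ne^{c_\Phi MT}\text{ for all }T\ge0\},\qquad n\in\mathbb N,
\]
have empty interior. Outside their union, $e^{-c_\Phi Mt}\norm{\omega(t,\cdot)}_{H^\Phi}$ is unbounded on $[0,\infty)$. By \eqref{eq:lossless}, it is bounded on compact intervals, so its upper limit at infinity is infinite.
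\end{proof}

Corollary \ref{co:sobolev} follows by applying Theorems \ref{th:transport} and \ref{th:sharp}(i) to $\Phi(\ell)=s\ell$, and by using (F1) and time reversal. At $t=0$, the upper bound holds because a datum in $H^\sigma$ with $\sigma>s$ would stay in $H^s$ for a short time, by Theorem \ref{th:transport}.

\begin{thebibliography}{99}

\bibitem{AS} T.~Alazard and A.~R.~Said, \emph{Generic small-scale creation in the two-dimensional Euler equation}, arXiv:2603.13079.

\bibitem{ACM} G.~Alberti, G.~Crippa, and A.~L.~Mazzucato, \emph{Loss of regularity for the continuity equation with non-Lipschitz velocity field}, Ann. PDE 5 (2019), Paper No.~9.

\bibitem{A} H.~Aref, \emph{Stirring by chaotic advection}, J. Fluid Mech. 143 (1984), 1--21.

\bibitem{BC} H.~Bahouri and J.-Y.~Chemin, \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Rational Mech. Anal. 127 (1994), 159--181.

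\bibitem{BL} J.~Bourgain and D.~Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015), 97--157.

\bibitem{BN} E.~Bru\`e and Q.-H.~Nguyen, \emph{Sobolev estimates for solutions of the transport equation and ODE flows associated to non-Lipschitz drifts}, Math. Ann. 380 (2021), 855--883.

\bibitem{CZ} X.~Chen and Z.~Zhang, \emph{Double exponential growth for the Euler equation on the whole plane}, arXiv:2611.11705.

\bibitem{CCS} G.~Ciampa, G.~Crippa, and S.~Spirito, \emph{Propagation of logarithmic regularity and inviscid limit for the 2D Euler equations}, arXiv:2402.07622.

\bibitem{CMO} D.~C\'ordoba, L.~Mart\'inez-Zoroa, and W.~O\.za\'nski, \emph{Instantaneous gap loss of Sobolev regularity for the 2D incompressible Euler equations}, Duke Math. J. 173 (2024); arXiv:2210.17458.

\bibitem{CDL} G.~Crippa and C.~De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008), 15--46.

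\bibitem{DMS} N.~De Nitti, D.~Meyer, and C.~Seis, \emph{Optimal regularity for the 2D Euler equations in the Yudovich class}, arXiv:2403.13691.

\bibitem{D} S.~A.~Denisov, \emph{Double exponential growth of the vorticity gradient for the two-dimensional Euler equation}, Proc. Amer. Math. Soc. 143 (2015), 1199--1210.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem{EJ} T.~M.~Elgindi and I.-J.~Jeong, \emph{On singular vortex patches, I: Well-posedness issues}, Mem. Amer. Math. Soc.; arXiv:1903.00833.

\bibitem{FJ} L.~Franchi and C.~J.~P.~Johansson, \emph{Unbounded DiPerna--Lions commutators for Osgood--Sobolev vector fields}, arXiv:2611.34906.

\bibitem{G} E.~Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

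\bibitem{J} I.-J.~Jeong, \emph{Loss of regularity for the 2D Euler equations}, J. Math. Fluid Mech. 23 (2021); arXiv:2108.09928.

\bibitem{KS} A.~Kiselev and V.~\v{S}ver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. (2) 180 (2014), 1205--1220.

\bibitem{MB} A.~J.~Majda and A.~L.~Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{MP} C.~Marchioro and M.~Pulvirenti, \emph{Mathematical Theory of Incompressible Nonviscous Fluids}, Springer, 1994.

\bibitem{P} R.~T.~Pierrehumbert, \emph{Tracer microstructure in the large-eddy dominated regime}, Chaos Solitons Fractals 4 (1994), 1091--1110.

\bibitem{Y} V.~I.~Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

\bibitem{Z} A.~Zlato\v{s}, \emph{Exponential growth of the vorticity gradient for the Euler equation on the torus}, Adv. Math. 268 (2015), 396--403.

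\end{thebibliography}

\end{document}
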